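# Sharp thresholds for uniqueness of uniformly elliptic diffusions and their invariant measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that the periodic stationary Fokker–Planck–Kolmogorov equation has a unique probability density solution for every uniformly elliptic $A\in W^{1,p}$ if and only if $p\ge n$. It has a unique one for every uniformly elliptic $A$ that is continuous outside a given compact set $K$ if and only if $K$ has Hausdorff dimension zero. In the counterexamples, uniqueness also fails for the homogenized operator, the Dirichlet problem and the martingale problem. In particular, weak uniqueness can fail for coefficients that are smooth outside a line segment. The same construction disproves weak uniqueness for time-dependent uniformly nondegenerate diffusions in the plane.

## 1. Introduction

A symmetric matrix field $A$ is *uniformly elliptic* if $cI\le A\le CI$ for positive constants $c,C$. Let $L=A:D^2+b\cdot\nabla$ with $b$ bounded. An *invariant density* on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ is a function $r\in L^1$ such that
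$$r\ge0,\qquad \int r=1,\qquad \int r\,L\phi=0\quad\text{for all }\phi\in C^\infty(\mathbb T^n).$$
When $b=0$, the effective matrix of periodic homogenization is $\bar A=\int Ar$.

Sprekeler, Süli and Zhang [SSZ] approximate invariant densities and effective matrices when $A\in W^{1,p}$ with $p>n$, or under a Cordes-type condition; see also [Sp]. We ask how rough $A$ can be before these objects cease to be determined by the coefficients. The general problem of optimal uniqueness conditions is raised in [BRS].

### Previous results

Uniqueness of invariant densities is closely related to *weak uniqueness*. This means uniqueness in law of the diffusion, or uniqueness of the limit of Dirichlet solutions under smooth approximation of the coefficients.

* Weak uniqueness holds for continuous $A$ [SV], under the Cordes condition, and for $A\in\mathrm{VMO}$, which includes $W^{1,n}$ [CFL]. Krylov [K4] proved strong uniqueness for $W^{1,n}$ coefficients.
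* For measurable coefficients it holds in one space dimension, and in the plane when they do not depend on time [SV, §7.3].
* After work of Cerutti–Escauriaza–Fabes [CEF] and Krylov [K2] on countable sets, Safonov [S1] proved weak uniqueness when $A$ is continuous outside a closed set of zero $\alpha$-dimensional Hausdorff measure. Here $\alpha>0$ depends on the dimension and the ellipticity.
* Discontinuities along a line or a hyperplane have been treated under additional structural assumptions [K3, G, KK].
* Nadirashvili [N] showed that weak uniqueness can fail for measurable $A$ when $n\ge3$; see also Safonov [S2].

I know of no earlier counterexample with Sobolev coefficients, with discontinuities confined to a line, or in the time-dependent plane.

### New results

**Theorem 1.** Let $n\ge3$ and $1\le p<n$, and let $K\subset\mathbb R^n$ be any compact set of positive Hausdorff dimension. There are a compact set $E\subset K$, an open ball $B\supset E$ of radius $\frac12$, and a diagonal uniformly elliptic field
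$$A\in C^\infty(\mathbb R^n\setminus E)\cap W^{1,p}_{\rm loc}(\mathbb R^n),$$
equal to $I$ outside a compact set. There are also smooth fields $A_k^\pm$ with common ellipticity bounds and $\|A_k^\pm-A\|_{W^{1,p}}\to0$. They have the following properties.

1. The equation $dX_t=\sqrt{2A(X_t)}\,dw_t$ has two weak solutions that start at the same point of $B$ and have different exit distributions from $B$.
2. For some $g\in C^\infty(\partial B)$, the solutions of $A_k^\pm:D^2u=0$ in $B$, $u=g$ on $\partial B$, converge uniformly to two different limits.
3. The restrictions of $A$ and $A_k^\pm$ to the unit cube circumscribed about $B$ extend periodically without new singularities. The periodic operator $A:D^2$ has two invariant densities $r^\pm\in L^{n/(n-1)}$. The matrices $\int Ar^\pm$ are the limits of the effective matrices of $A_k^\pm$, and they are not proportional.

**Theorem 2.** Let $d\ge2$, and let $p,q\in[1,\infty]$ satisfy $d/p+2/q>1$. There is a diagonal uniformly elliptic field $\sigma(t,x)$ on $\mathbb R\times\mathbb R^d$, constant outside a compact set and with $\nabla_x\sigma\in L^q_tL^p_x$, such that uniqueness in law fails for
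$$dX_t=\sigma(t,X_t)\,dw_t,\qquad X_0=0.$$
The field is smooth outside $E'\times\{0\}$, where $E'\subset(0,1)$ is compact and can be given arbitrarily small Hausdorff dimension.

The case $d=2$ settles the dimension left between [SV] and [N]. Taking $p=\infty$ shows that the exponent in Itô's condition $\sigma\in L^2_t\mathrm{Lip}_x$ cannot be lowered, even for weak uniqueness with nondegenerate noise. Theorem 2 covers the entire supercritical range. For positive results in subcritical and critical classes, under additional hypotheses on the oscillation of $\sigma$, see [Z, K5].

The ellipticity ratio in Theorem 1 must deteriorate as $p\uparrow n$ or $\dim_HK\downarrow0$, as the next theorem shows. Let $\mathcal C_\Lambda$ be the class of measurable pairs $(A,b)$ on $\mathbb T^n$ with $I\le A\le\Lambda I$ and $|b|\le\Lambda$.

**Theorem 3.** For $n\ge2$ and $\Lambda\ge1$ there is $\gamma=\gamma(n,\Lambda)\in(0,1)$ such that $(A,b)\in\mathcal C_\Lambda$ has exactly one invariant density $r$ in each of these cases:

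1. $A$ is continuous outside a compact set $K$ with $\mathcal H^\gamma(K)=0$.
2. $A\in W^{1,p}$ with $n-\gamma<p<\infty$.

In case 2, every invariant density $r'$ of every $(A',b')\in\mathcal C_\Lambda$ satisfies
$$\|r-r'\|_{L^1}\le C\big(\|A-A'\|_{L^1}+\|b-b'\|_{L^1}\big)^{\vartheta}.$$
Here $\vartheta=\vartheta(n,\Lambda,p)>0$, and $C$ depends only on $n,\Lambda,p$ and $\|\nabla A\|_{L^p}$.

Case 1 is the periodic counterpart of Safonov's theorem. Case 2 goes beyond both that theorem and the VMO theory, since the points where $A$ fails to be VMO may be dense. It also shows that mollifying $A$, which places it in the setting of [SSZ], causes only an algebraic error in $r$.

Theorems 1 and 3 together give both thresholds.

**Corollary 4.** Let $n\ge3$.

* The invariant density is unique for all uniformly elliptic $A\in W^{1,p}(\mathbb T^n)$ and bounded $b$ if and only if $p\ge n$.
* For compact $K\subset\mathbb T^n$, it is unique for all uniformly elliptic $A$ continuous outside $K$ and bounded $b$ if and only if $\dim_HK=0$.

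### Method and credit

We construct a family $W(x;\theta)=u(x)+\theta v(x)$ whose members are all subsolutions of one equation outside finitely many small boxes. Each box has an interval of parameters $\theta$ for which ellipticity cannot be restored inside it.

We show that a box can be moved and shrunk by an arbitrarily large factor while its interval grows only slightly. It can also be split into two boxes with shorter intervals. If splitting occurs often enough, two parameters $\pm\Theta$ avoid all the intervals. Then $W(\cdot;\Theta)$ and $W(\cdot;-\Theta)$ are limits of subsolutions for two approximations of the same operator, but their average violates the maximum principle.

Producing nonuniqueness by a multiscale construction goes back to [N, S2]. Localized one-dimensional modifications are standard in convex integration. Le–Sun–Tran [LST] use three successive splittings, protected by two transverse directions, and a smooth selection of coefficients to disprove $W^{1,1}$ estimates. Dong–Li [DL] use splittings in space and time. What is added here is the parameter interval and its control independently of the sizes and positions of the boxes.

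## 2. A model and its refinements

Throughout Sections 2 and 3, $n\ge3$, $Q=[-\frac12,\frac12]^n$ and $B=B_{1/2}(0)$. Put
$$P_i=\partial_i^{m_i},\qquad m_2=\dots=m_n=2,\qquad m_1\in\{1,2\}.$$
The *elliptic case* is $m_1=2$. In the *parabolic case* $m_1=1$, the variable $x_1$ is time and $n=d+1$.

Let $\mathbb A$ be the two-dimensional space of affine functions of $\theta\in\mathbb R$, with a fixed norm. For $W:\mathbb R^n\to\mathbb A$ we write $W(x;\theta)$ for its values and $PW=(P_1W,\dots,P_nW)$.

### 2.1. Good tuples

Call $z\in\mathbb A^n$ *good* if it has entries of both positive and negative slope and $\max_i z_i(\theta)>0$ for every $\theta$. Good tuples form an open set.

**Lemma 5.** There is a smooth map $\mathfrak a$ from good tuples to $(0,\infty)^n$ such that $\sum_i\mathfrak a_i(z)z_i$ is a positive constant function. It commutes with permutations of the entries. It is unchanged when $z$ is multiplied by a positive number or composed with an affine bijection of $\mathbb R$.

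*Proof.* Write $z_i'$ for the slopes, and consider
$$\Big\{a\in(0,\infty)^n:\ \sum a_i=1,\ \ \sum a_iz_i'=0,\ \ \sum a_iz_i(0)>0\Big\}.$$
At a minimum point of $\max_i z_i$, some convex combination of the active entries has slope zero. This combination is a positive constant. Because both signs of slope occur, there is also a vector with strictly positive entries orthogonal to $(z_i')$. Adding a small multiple of it and normalizing shows that the displayed set is nonempty.

The set is bounded, convex and relatively open in an affine space depending smoothly on $z$. On it, the function $\sum\log a_i+\log\sum a_iz_i(0)$ has negative definite Hessian and tends to $-\infty$ at the boundary. Let $\mathfrak a(z)$ be its unique maximizer. Smoothness follows from the implicit function theorem, and the invariances follow from uniqueness. ∎

### 2.2. The model

Fix $\varepsilon\in(0,\frac18]$, and set $H=2^n$ and $\tau=\varepsilon/(32H)$. We will choose $\eta>0$ small depending on $n,\varepsilon$, and then $\rho>0$ small depending also on $\eta$.

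Let $\delta$ be an even smooth function supported in $(-\rho,\rho)$, with $0\le\delta\le1/\rho$ and $\int\delta=1$. A *profile* is a function
$$\varphi(s)=o+c\,\delta(s),\qquad o,c\in\mathbb A.$$
We call $o$ its *background*. The model profiles $\varphi_i=o_i+c_i\delta$ are:

| $i$ | $o_i(\theta)$ | $c_i(\theta)$ |
|---|---|---|
| $1$ | $\tau(2+\theta)$ | $\theta-1+\varepsilon$ |
| $2$ | $\tau(2-\theta)$ | $-\theta-1$ |
| $3$ | $\tau(2+\theta)$ | $\theta-1$ |
| $\ge4$ | $\tau$ | $-1$ |

Fix a smooth cutoff $0\le\zeta\le1$, equal to $1$ on $[-H,H]$ and supported in $(-2H,2H)$. The *mass* of a profile is $\mu(\varphi)=\int\zeta\varphi\in\mathbb A$. By the choice of $\tau$,
$$o_i(\theta)>0,\qquad \mu(\varphi_i)(\theta)\le c_i(\theta)+\varepsilon/2\qquad\text{for }|\theta|<2.\tag{1}$$

Let $J$ be a compact interval on which $o>0$. The profile $o+c\delta$ *guards $J$ on the right* if $o$ and $c$ have positive slopes and $c(\max J)\ge0$. Every value of such a profile has positive slope and is positive on $[\max J,\infty)$. Guarding on the left is defined symmetrically. We will use the following immediate criterion.

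> **(G)** A tuple is good if one entry has positive slope and is positive at $\max J$, one has negative slope and is positive at $\min J$, and some entry is positive throughout $J$.

Define $W_0(x)=\sum_i\eta^iF_i(x_i)$, where
$$F_i(s)=\tfrac12o_is^2+\tfrac12c_i\int|s-s'|\,\delta(s')\,ds'\qquad\text{if }m_i=2,$$
and $F_1(s)=o_1s+c_1\int_{-\infty}^s\delta$ if $m_1=1$. Then
$$P_iW_0=\eta^i\varphi_i(x_i).$$
The interval $[-1,1]$ is guarded on the left by $\varphi_2$, and on the right by both $\varphi_1$ and $\varphi_3$. By (G), $PW_0$ is good outside $(-\rho,\rho)^n$.

Only finitely many pairs $(o,c)$ and intervals $J$ occur in the rest of this section, and they are determined by $n$ and $\varepsilon$. Constants $C$ depend only on these data. In particular, they do not depend on $\eta$, $\rho$, or the size $h$ below.

### 2.3. Replacing one profile

A *packet* is either one profile $\varphi^0$ with position $y_0=0$, or two profiles $\varphi^\pm$ with positions $y_\pm=\pm2H$. It is *admissible on $J$* if its backgrounds are positive on $J$ and the sum $\mu$ of its masses is negative on $J$.

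For an order $m\in\{1,2\}$ and a size $h$, put $\ell=h^{2/m}$ and choose *sites* as follows.

* If $m=2$, let $0<h\le\rho$. There is one site, an arbitrary point of $[-\rho,\rho]$.
* If $m=1$, let $h$ be sufficiently small depending on $\rho$. Divide $[-\rho,\rho]$ into $N=\lceil1/\rho\rceil$ equal intervals. The sites are their midpoints.

For each site $s_*$ and each position $y_\nu$, the interval $|s-s_*-\ell y_\nu|\le H\ell$ is called a *block*.

**Lemma 6.** Let $\varphi=o+c\delta$ with $o>0$ on $J$, and let a packet admissible on $J$ be given. Let $0<\alpha_0\le1$ and $\eta^{2n}\le\alpha\le1$. If $\rho$ is small enough, there is a smooth $g:\mathbb R\to\mathbb A$, supported in $[-C\rho,C\rho]$ and with $|g|\le C\alpha$, such that $f=\alpha_0\varphi+g^{(m)}$ satisfies:

* On each block, $f(s)=\alpha\ell^{-m}\varphi^\nu\big((s-s_*)/\ell-y_\nu\big)$.
* For $s$ outside the blocks, $f(s)$ is positive on $J$.

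*Proof.* Write $y=(s-s_*)/\ell$ and
$$\omega(y)=\sum_\nu\zeta(y-y_\nu),\qquad \Pi(y)=\sum_\nu(\zeta\varphi^\nu)(y-y_\nu).$$
The summands have disjoint supports in $(-4H,4H)$. Moreover, $\int\Pi=\mu$ and $\int(1+|y|)|\Pi|\le C$.

Fix an even smooth $\kappa\ge0$ of integral one, supported in $(-1,1)$. With $Y\ge5H$ and $e_\pm\in\mathbb A$ to be chosen, set
$$f=\alpha_0(1-\omega(y))\,o+\alpha h^{-2}\big[\Pi(y)+e_+\kappa(y-Y)+e_-\kappa(y+Y)\big].\tag{2}$$
This function has both required properties whenever $e_\pm>0$ on $J$. We have
$$f-\alpha_0\varphi=\alpha h^{-2}\big[\Pi+e_+\kappa(y-Y)+e_-\kappa(y+Y)-\mathcal E\big],$$
where
$$\mathcal E=\frac{\alpha_0h^2}{\alpha}\big(\omega(y)\,o+c\,\delta(s)\big).$$

*Order two.* Here $ds=h\,dy$, and $|y|\le2\rho/h$ on the support of $\delta(s)$. Hence
$$\int(1+|y|)|\mathcal E|\,dy\le C\rho/\alpha.$$
Choose $e_\pm$ so that $f-\alpha_0\varphi$ has zero integral and zero first moment:
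$$e_++e_-=\int(\mathcal E-\Pi)\,dy,\qquad Y(e_+-e_-)=\int y(\mathcal E-\Pi)\,dy.$$
Then $|e_\pm+\mu/2|\le C/Y+C\rho/\alpha$. Fix $Y$ large depending only on $n,\varepsilon$, and then take $\rho$ small. This makes $e_\pm$ positive on $J$.

The moment conditions give a compactly supported $g$ with $g''=f-\alpha_0\varphi$. Its support lies in $|s|\le(Y+2)\rho$. Integrating from the left when $s\le s_*$, and from the right when $s\ge s_*$, gives
$$|g|\le\int|s-s_*|\,|f-\alpha_0\varphi|\,ds\le C\alpha.$$

*Order one.* Take $(Y+1)h^2<\rho/N$. Use (2) on each of the $N$ intervals $I$, and put $f=\alpha_0o$ elsewhere. The result is smooth.

Since $\int_I\delta\le2\rho$ and $ds=h^2dy$, the integral of $|\mathcal E|\,dy$ over the range corresponding to $I$ is at most $C\rho/\alpha$. Choose $e_+=e_-$, depending on $I$, so that $\int_I(f-\alpha_0\varphi)=0$. Then $|e_\pm+\mu/2|\le C\rho/\alpha$, so again $e_\pm>0$ on $J$. The primitive $g$ vanishes at the endpoints of each $I$, and on $I$ we have $|g|\le\int_I|f-\alpha_0\varphi|\le C\alpha$. ∎

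We now localize this replacement. A box
$$\prod_j[s_j-R_j\ell_j,\ s_j+R_j\ell_j]$$
is *separated* for $W$ if, on the box,
$$P_jW=\alpha_j\ell_j^{-m_j}\varphi^{(j)}\big((x_j-s_j)/\ell_j\big),\qquad j=1,\dots,n,$$
for some profiles $\varphi^{(j)}$ and *amplitudes* $\alpha_j>0$.

**Lemma 7.** Consider a separated box with all $R_j\ge2^{-n}$, and a direction $i$ with $s_i=0$, $\ell_i=1$ and $\alpha_i\le1$. Suppose that all backgrounds are positive on $J$, and that two directions other than $i$ guard $J$ on opposite sides. Take a packet admissible on $J$, a size and sites of order $m_i$, and an amplitude $\alpha\le1$ with
$$\eta^{2n}\le\alpha\le\eta\min_{j\ne i}\alpha_j.$$
Form new boxes by replacing the $i$-th side by a block and halving every other $R_j$.

If $\eta$ and then $\rho$ are small enough, one can add to $W$ a smooth function bounded by $C\alpha$, supported in the interior of the old box, so that:

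* $PW$ is good on the old box outside the new boxes.
* Each new box is separated. Direction $i$ carries the corresponding packet profile, with amplitude $\alpha$, scale $h^{2/m_i}$ and $R_i=H$. The other profiles, amplitudes and scales are unchanged.

*Proof.* Take $g$ from Lemma 6. Let $\chi$ be a fixed smooth cutoff supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Add the function
$$g(x_i)\prod_{j\ne i}\chi\Big(\frac{x_j-s_j}{R_j\ell_j}\Big).$$
Its support is interior to the old box when $\rho$ is small. The second assertion is immediate.

For $j\ne i$, the entry $P_jW$ changes only where $|x_j-s_j|>R_j\ell_j/2$. There $\varphi^{(j)}$ equals its background $o^{(j)}$, so the new entry is
$$\alpha_j\ell_j^{-m_j}\big(o^{(j)}+O(\eta)\big).$$
For small $\eta$, this entry is positive on $J$. If $j$ is a guard, it also keeps the sign of its slope. The first two conditions in (G) therefore hold throughout the old box.

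The third condition holds wherever $|x_j-s_j|>R_j\ell_j/2$ for some $j\ne i$. At all remaining points $P_iW=f(x_i)$, which is positive on $J$ outside the blocks. ∎

### 2.4. Reproducing the model

A *child* consists of a center $y\in\mathbb R^n$, a size $h$, an ordering $(i_1,\dots,i_n)$ of the axes, and an affine bijection $T$ of $\mathbb R$. In the parabolic case we require $i_1=1$. A child defines
$$(Sx)_{i_k}=y_{i_k}+h^{2/m_k}x_k,\qquad (\mathcal RV)(x;\theta)=\eta^n\,V(S^{-1}x;T\theta).$$
These maps satisfy
$$(P_{i_k}\mathcal RV)(Sx;\theta)=\eta^nh^{-2}(P_kV)(x;T\theta).\tag{3}$$

A *refinement* is a function $\Phi\in C_c^\infty(\operatorname{int}Q;\mathbb A)$, together with finitely many children, such that:

* **(R1)** The boxes $SQ$ are disjoint and lie in $[-2\rho,2\rho]^n$. On each of them, $P(W_0+\Phi)=P\mathcal RW_0$.
* **(R2)** $P(W_0+\Phi)$ is good outside the interiors of these boxes.
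* **(R3)** $|\Phi|\le C\eta^{n+1}$.

Put $T_\pm\theta=\frac12\pm\frac54\theta$.

**Proposition 8.** For all sufficiently small $\eta$, and all sufficiently small $\rho$ depending on $\eta$, the following refinements exist.

* **Move (elliptic).** Given $0<h\le\rho$, $y\in[-\rho,\rho]^n$ and an axis $j$, there is a refinement with one child of center $y$ and size $h$. It satisfies $i_2\ne j$ and $T\theta=\pm(1-2\varepsilon)\theta$ for one choice of sign.
* **Split (elliptic).** Given $0<h\le\rho$, an axis $j\ne2$, and $y^\pm\in[-\rho,\rho]^n$ with $y_j^+-y_j^-=4Hh$, there is a refinement with two children of centers $y^\pm$, size $h$, and parameter maps $T_\pm$.
* **Time split (parabolic).** For every sufficiently small $h$ there is a refinement with $2N$ children of size $h$, centered on the $x_1$-axis. Their boxes lie in $|x_1|<\rho$, and each has parameter map $T_+$ or $T_-$.

*Proof.* The box $Q$ is separated for $W_0$, with $R_j=\frac12$, $\ell_j=1$ and amplitudes $\eta^j$. We apply Lemma 7 once in each direction. At step $k$ we replace the profile in direction $i_k$ by $\varphi_k(\cdot;T\theta)$, with amplitude $\eta^{n+k}$. The hypotheses on amplitudes and on the $R_j$ hold at each step. It remains to check the guards and the masses.

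*Step 1.* Let $i_1=j$ for a split, and $i_1=1$ otherwise. Use $J=[-1,1]$. Its guards are direction $2$ and a direction $i'\in\{1,3\}\setminus\{i_1\}$.

For a move, use the single profile $\varphi_1(\cdot;T\theta)$ and the site $y_1$. By (1), its mass is at most $-\varepsilon/2$ on $J$.

For either kind of split, use the two profiles $\varphi_1(\cdot;T_\pm\theta)$. Their backgrounds are positive on $J$, since $T_\pm J=[-\frac34,\frac74]$. The sum of their masses is the constant
$$2\mu(\varphi_1)(\tfrac12)\le-1+3\varepsilon<0.$$
In the elliptic case take the site $(y_j^++y_j^-)/2$.

From now on work separately in each resulting box, in the parameter $\theta'=T\theta$. The left endpoint of $T([-1,1])$ is at least $-1+2\varepsilon$. Also $T((-2,2))\supset[-1,1]$, so all old and new backgrounds are positive for $|\theta'|\le1$.

Let $i_3$ be whichever of $2,i'$ is the left guard in the parameter $\theta'$, and let $i_2$ be the other. Order the remaining axes arbitrarily. For a move, the two signs of $T$ give $i_2=3$ and $i_2=2$, so we can arrange $i_2\ne j$.

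*Step 2.* Use the $\theta'$-interval $[-1+\varepsilon,1-\varepsilon]$. Direction $i_3$ guards it on the left. Direction $i_1$, which now carries $\varphi_1$, guards it on the right. By (1), $\mu(\varphi_2)\le-\varepsilon/2$ on this interval. Insert $\varphi_2$ in direction $i_2$.

*Steps $k=3,\dots,n$.* Use the $\theta'$-interval $[-1,1-\varepsilon]$, guarded by directions $i_2$ and $i_1$. On it $\mu(\varphi_k)\le-\varepsilon/2$. Insert $\varphi_k$ in direction $i_k$.

In steps $k\ge2$, the site is the $i_k$-th coordinate of the desired center. For a time split it is $0$.

The final box has all $R_j\ge H/2^{n-1}=2$, so it contains $SQ$. On it the resulting tuple is $P\mathcal RW_0$, by (3). This proves (R1). Property (R2) follows from Lemma 7 and the goodness of $PW_0$ outside $(-\rho,\rho)^n$. The functions added at step $k$ have disjoint supports and are bounded by $C\eta^{n+k}$, which gives (R3). ∎

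## 3. Proofs of Theorems 1 and 2

Refinements can be iterated. For a composition of children, let $S,T,\mathcal R$ denote the composed maps. We call $SQ$ a *cell* of $W$ if $PW=P\mathcal RW_0$ on it. To *refine* the cell is to add $\mathcal R\Phi$ to $W$. By (3) and (R1), its children are cells of the new function.

Starting from $W_0$ and $E_0=Q$, we will construct smooth functions $W_k$ and nested compact sets $E_k$. Each $E_k$ is a finite disjoint union of cells of $W_k$ of size $\lambda^k$, where $\lambda$ can be chosen arbitrarily small. Only finitely many different refinements will be used. We will also find $\Theta>0$ such that
$$|T(\pm\Theta)|\ge4\quad\text{for every cell of every }E_k.\tag{4}$$
For this we use
$$|T_\pm\theta|\ge\tfrac98|\theta|\qquad\text{when }|\theta|\ge4.\tag{5}$$

### 3.1. The cells in the parabolic case

Take $\varepsilon=\frac18$, and refine every cell by the same time split with $h=\lambda$. Then (4) holds with $\Theta=4$. Moreover,
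$$E_k=E_k'\times[-\lambda^k/2,\lambda^k/2]^d,$$
where $E_k'$ consists of $(2N)^k$ intervals of length $\lambda^{2k}$. The number $N$ does not depend on $\lambda$.

### 3.2. The cells in the elliptic case

Fix $0<d_0<\dim_HK$. Frostman's lemma [M, Theorem 8.8] gives a nonzero measure $\nu$ on $K$ with $\nu(B_s(x))\le s^{d_0}$ for all $x,s$. Translate so that $0\in\operatorname{supp}\nu$. Put $d_1=d_0/(2n+2)$, and choose $\varepsilon$ so small that
$$(9/8)^{d_1}(1-2\varepsilon)\ge1.\tag{6}$$
After fixing $\eta$ and $\rho$, put $G=\lceil4H/\rho^2\rceil$. Let $\lambda\le\rho$ be the reciprocal of an integer, small enough that $\lambda^{d_0/2}\le\frac12(2G)^{-n}$.

**A tree of cubes.** Start with the half-open cube of side $\rho$ centered at $0$. Divide each selected cube $F$ into $\lambda^{-n}$ equal subcubes, and let $F'$ be one of largest measure.

If $\nu(F')\ge\frac12(2G)^{-n}\nu(F)$, select only $F'$.

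Otherwise, consider the subcubes whose centers are less than $G$ subcube side lengths from that of $F'$ in the maximum norm. Together they carry less than half of $\nu(F)$. Hence some more distant subcube $F''$ has measure at least $\frac12\lambda^n\nu(F)$. Select both $F'$ and $F''$, and say that $F$ *branches*.

If a cube $F$ of generation $k$ has $l$ branching ancestors, then
$$c\,\lambda^{(n+1)l+d_0k/2}\le\nu(F)\le C\lambda^{d_0k}.$$
Consequently
$$l\ge d_1k-C_0,\tag{7}$$
with $C_0$ independent of $k$ and $F$.

**The cells.** To each selected cube of generation $k$ we attach the concentric closed cube of side $\lambda^k$, and make it a cell of $W_k$ by induction. In the coordinates of this cell, the selected subcubes have centers in $\rho Q$.

If there is one selected subcube, apply a move to its center with $h=\lambda$.

If there are two, their centers have maximum-norm distance $s\in[G\rho\lambda,\rho]$, attained along some axis $j$. Apply a split along this axis with $h=s/(4H)$, and note that $\lambda/\rho\le h\le\rho$. Then, in each child, apply a move with center $0$ and size $\lambda/h\le\rho$.

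A split requires $j\ne2$ in the coordinates of the cell. Every generation ends with a move, and we use the freedom in $i_2$ to ensure this for the next generation. At the root, relabel the axes if necessary. The centers lie on a fixed finite grid in cell coordinates, so finitely many refinements suffice.

There are at most $2^k$ cells in $E_k$, and each meets $K$. Thus $\bigcap_kE_k\subset K$.

Along a branch, every generation has exactly one move, possibly preceded by a split. As long as (4) holds in earlier generations, (5)–(7) give
$$|T(\pm\Theta)|\ge(9/8)^l(1-2\varepsilon)^k\,\Theta\ge(9/8)^{-C_0}\Theta.$$
So (4) follows by induction if $\Theta$ is large.

### 3.3. The limit violates the maximum principle

We now treat both cases together. Put $E=\bigcap_kE_k$. For small $\lambda$ we have $|E_k|\to0$, and for small $\rho$ we have $E_1\subset B$.

A cell obtained after $l$ individual refinements has amplitude factor $\eta^{nl}$, and its parameter map satisfies
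$$|T\theta|+2\le(5/4)^l(|\theta|+2).$$
Cells with the same $l$ are disjoint. By (R3), $W_k$ therefore converges uniformly to a continuous $W$, and
$$|W(x;0)-W_0(x;0)|\le C\eta^{n+1},\qquad C=C(n,\varepsilon).\tag{8}$$
Outside $E_k$ we have $W=W_k$, and $PW$ is good there.

Let $x^0=(-\rho,0,\dots,0)$. Put $\Gamma=\partial B$ in the elliptic case, and $\Gamma=\partial B\cap\{x_1\ge-\rho\}$ in the parabolic case.

We have $-1\le c_i(0)\le-\frac78$ and $0<o_i(0)\le2\tau$. If $m_i=2$, it follows that $F_i(s;0)\le-|s|/4$ for $|s|\le\frac12$. If $m_1=1$, then $F_1(s;0)\le-|s|/4+\rho$ for $-\rho\le s\le\frac12$. Also $F_i(x_i^0;0)\ge-\rho$ for every $i$. Hence
$$W_0(x^0;0)\ge-\rho,\qquad \max_\Gamma W_0(\cdot;0)\le-\eta^n/8+\rho.$$

Set $U^\pm=W(\cdot;\pm\Theta)$ and $U_k^\pm=W_k(\cdot;\pm\Theta)$. Then $U^++U^-=2W(\cdot;0)$. By (8), if $\eta$ and then $\rho$ were chosen small enough,
$$(U^++U^-)(x^0)>\max_\Gamma\,(U^++U^-).\tag{9}$$

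### 3.4. The coefficients

From here on, constants may depend on all the chosen parameters, but not on $k$.

Define $a=\mathfrak a(PW)$ outside $E$, and $a=(1,\dots,1)$ on $E$. Consider a refined cell with its children removed. By (3) and Lemma 5, $a\circ S$ equals $\mathfrak a(P(W_0+\Phi))$ there, up to a permutation of the entries. There are finitely many $\Phi$, and (R2) gives goodness on the closure of the corresponding part of $Q$. Outside $Q$, the values of $PW$ belong to the compact set $PW_0(\partial Q)$. Therefore all $a_i$ are bounded above and below by positive constants.

We next fill in the cells of $E_k$. For $|\theta|\ge4$ we have $|\varphi_i(s;\theta)|\le C|\theta|$, while
$$\varphi_3(s;\theta)\ge\tau|\theta|\quad(\theta\ge4),\qquad \varphi_2(s;\theta)\ge\tau|\theta|\quad(\theta\le-4).$$
By (4), each cell of $E_k$ thus has constant vectors $v^\pm$ with $\sum_iv_i^\pm P_iU_k^\pm\ge0$ throughout the cell. We may take one entry of $v^\pm$ to be a fixed large constant and all the others to be $1$.

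Fix a smooth cutoff $0\le\xi_0\le1$, supported in $\operatorname{int}Q$ and equal to $1$ on $\frac12Q$. On each cell $SQ$ of $E_k$, put $\xi=\xi_0\circ S^{-1}$ and
$$a_k^\pm=(1-\xi)\,\mathfrak a(PW_k)+\xi v^\pm.$$
This is well defined because $PW_k$ is good outside $S((-\rho,\rho)^n)$. Outside $E_k$, put $a_k^\pm=a$. The fields $a_k^\pm$ are smooth, have common positive upper and lower bounds, and satisfy $\sum_ia_{k,i}^\pm P_iU_k^\pm\ge0$ everywhere.

We make two final adjustments, keeping the same notation. First divide each field by its first entry. Then replace each field $a$ by $\psi a+(1-\psi)(1,\dots,1)$, where $0\le\psi\le1$ is smooth, equal to $1$ on $Q$ and supported in $2Q$. With $L_k^\pm=\sum_ia_{k,i}^\pm P_i$, we obtain
$$L_k^\pm U_k^\pm\ge-C(1-\psi).\tag{10}$$

Since only finitely many patterns occur,
$$|\nabla(a_{k+1}^\pm-a_k^\pm)|\le C\lambda^{-k}\mathbf 1_{E_k},\tag{11}$$
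where $\nabla$ is the spatial gradient in the parabolic case.

*Elliptic case.* Let $A=\operatorname{diag}a$ and $A_k^\pm=\operatorname{diag}a_k^\pm$. The $L^p$ norm in (11) is at most $C(2\lambda^{n-p})^{k/p}$. For small $\lambda$ this is summable. So $A\in W^{1,p}_{\rm loc}$ and $\|A_k^\pm-A\|_{W^{1,p}}\to0$.

*Parabolic case.* Let $\sigma=\operatorname{diag}(\sqrt{2a_2},\dots,\sqrt{2a_n})$, with time $t=x_1+\rho$. The $L^q_tL^p_x$ norm in (11) is at most
$$C\big((2N)^{1/q}\lambda^{d/p+2/q-1}\big)^k.$$
This is summable for small $\lambda$, so $\nabla_x\sigma\in L^q_tL^p_x$. The singular set lies on the time axis and has Hausdorff dimension at most $\log(2N)/\log(\lambda^{-2})$, which tends to zero with $\lambda$.

### 3.5. Nonuniqueness

**The martingale problem.** Let $\mathbb P_k^\pm$ be the law of the diffusion with generator $L_k^\pm$ started at $x^0$. In the parabolic case its first coordinate is $-\rho+t$. The coefficients are uniformly bounded, so subsequences converge weakly to laws $\mathbb P^\pm$.

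By Krylov's elliptic and parabolic estimates [K1, Chapter 2], the expected time spent before time $t$ in an open set $O\subset2Q$ is at most $C_t|O|^{1/n}$, uniformly in $k$. This bound passes to the limits by lower semicontinuity. For $k\ge j$, both $a_k^\pm$ and $a$ equal the smooth field $a_j^\pm$ outside $E_j$. Letting first $k\to\infty$ and then $j\to\infty$ shows that both $\mathbb P^\pm$ solve the martingale problem for $\sum_ia_iP_i$.

By (10),
$$U_k^\pm(X_t)+C\int_0^t(1-\psi)(X_s)\,ds$$
is a $\mathbb P_k^\pm$-submartingale. The functions $U_k^\pm$ converge uniformly and have at most quadratic growth, and all moments of $X_t$ are bounded uniformly in $k$. So the corresponding process with $U^\pm$ is a $\mathbb P^\pm$-submartingale.

Stop at the exit time $t_B$ from $B$, which is almost surely finite. Since $\psi=1$ on $B$,
$$\mathbb E^\pm U^\pm(X_{t_B})\ge U^\pm(x^0).$$
Both exit distributions are supported on $\Gamma$. If they were equal, adding the two inequalities would contradict (9). This proves Theorem 2 and part 1 of Theorem 1.

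**The Dirichlet problem.** Let $u_k^\pm$ solve $L_k^\pm u=0$ in $B$ with boundary values $g=U^+|_{\partial B}$. For $k\ge1$ we have $U_k^\pm=U^\pm$ near $\partial B$. By (10) and the maximum principle,
$$u_k^+\ge U_k^+,\qquad u_k^-+U_k^-\le\max_{\partial B}(U^++U^-).$$
Thus (9) gives $\liminf_k(u_k^+-u_k^-)(x^0)>0$. The global Krylov–Safonov estimate provides uniformly convergent subsequences. This proves part 2.

**Invariant densities.** Near $\partial Q$ we have $P_iW_k=\eta^i\varphi_i(x_i)$, and each $\varphi_i$ is constant near $\pm\frac12$. So the coefficient fields extend periodically and smoothly across $\partial Q$.

The function $\varphi_i-(o_i+c_i)$ has mean zero on $[-\frac12,\frac12]$, and $W_k-W_0$ is supported in $\operatorname{int}Q$. Hence on $Q$
$$\partial_i^2W_k=Z_i+\partial_i^2\widetilde W_k,\qquad Z_i=\eta^i(o_i+c_i),$$
for a smooth periodic $\widetilde W_k$. Note that $Z_i(0)<0$ for every $i$.

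Let $r_k^\pm$ be the invariant densities of the periodic operators $L_k^\pm$. Integrating (10) against them gives
$$\sum_iZ_i(\pm\Theta)\int a_{k,i}^\pm r_k^\pm\ge0.$$
By (12) below, $r_k^\pm$ is bounded in $L^{n/(n-1)}$. Since $a_k^\pm\to a$ in $L^n$, weak subsequential limits $r^\pm$ are invariant densities of $A:D^2$, and the effective matrices converge. With $\bar a_i^\pm=\int a_ir^\pm>0$, we get
$$\sum_i\bar a_i^+Z_i(\Theta)\ge0,\qquad \sum_i\bar a_i^-Z_i(-\Theta)\ge0.$$
If $\bar a^+$ and $\bar a^-$ were proportional, it would follow that $\sum_i\bar a_i^+Z_i(0)\ge0$, which is false. Passing to a common subsequence in the three arguments completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 3

Constants in this section depend only on $n$ and $\Lambda$ unless stated otherwise. We use the Aleksandrov–Bakelman–Pucci (ABP) estimate, the Krylov–Safonov Harnack and Hölder estimates, and the interior $W^{2,q}$ estimate for continuous leading coefficients [GT, Chapter 9].

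A smooth pair in $\mathcal C_\Lambda$ has a unique invariant density $r$. For bounded $f$, the periodic equation $Lu=f-\int fr$ is solvable, and Harnack's inequality gives $\operatorname{osc}u\le C\|f\|_\infty$. We also have the standard bound
$$\|r\|_{L^{n/(n-1)}}\le C.\tag{12}$$
To see this, let $f\ge0$, put $c=\int fr$, and solve $Lu=c-f$. Let $x_0$ be a maximum point of $u$. For a small fixed $\kappa>0$, we have $L(u-\kappa c|x-x_0|^2)\ge-f$ in $B_1(x_0)\subset\mathbb R^n$. The ABP estimate gives $\kappa c\le C\|f\|_{L^n}$, and (12) follows by duality.

Mollification and (12) give an invariant density for every pair in $\mathcal C_\Lambda$. Conversely, every invariant density comes from some smooth approximation. The regularization used to prove this is familiar from superposition principles [F].

**Lemma 9.** Let $r$ be an invariant density of $(A,b)\in\mathcal C_\Lambda$. There are smooth pairs $(A_t,b_t)\in\mathcal C_\Lambda$, converging almost everywhere to $(A,b)$ as $t\to0$, whose invariant densities converge to $r$ in $L^1$.

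*Proof.* With $G_t$ the periodic heat kernel, put
$$r_t=r*G_t,\qquad A_t=\frac{(Ar)*G_t}{r_t},\qquad b_t=\frac{(br)*G_t}{r_t}.$$
Then $r_t$ is invariant for $(A_t,b_t)\in\mathcal C_\Lambda$. It remains to show that $F=\{r=0\}$ is a null set.

We have $c_t=\int_Fr_t\to0$. Solve $L_tu_t=\mathbf 1_F-c_t$ with $\max u_t=0$. Since $L_t(-u_t)\le c_t$, the weak Harnack inequality gives $u_t\to0$ in measure. By the Hölder estimate, the convergence is uniform.

Suppose $x_0$ is a density point of $F$. For a small fixed $\kappa>0$ and small $t,s$, we have $L_t(u_t-\kappa|x-x_0|^2)\ge-\mathbf 1_{F^c}$ in $B_s(x_0)$. Applying the ABP estimate and letting $t\to0$ yields
$$\kappa s^2\le Cs\,|B_s(x_0)\setminus F|^{1/n}=o(s^2),$$
a contradiction. ∎

The next lemma is a quantitative periodic form of the one-point uniqueness principle of [CEF, K2, S1].

**Lemma 10.** There is $\gamma\in(0,1)$ such that, if two smooth pairs in $\mathcal C_\Lambda$ agree outside a ball of radius $s$, their invariant densities satisfy $\|r-r'\|_{L^1}\le Cs^\gamma$.

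*Proof.* Center the ball at $0$ and put $R_0=1/(4\Lambda)$. We may assume $s\le R_0/16$. In $B_{R_0}$ we have $L|x|\ge0$ away from $0$, and $L|x|^2\ge2$. So on subdomains of $B_R$, $R\le R_0$, functions with $|Lv|\le2$ obey the maximum and minimum principles up to an error $R^2$.

Let $f$ be smooth with $|f|\le1$. Solve $Lu=f-c$ and $L'u'=f-c'$, where $c=\int fr$ and $c'=\int fr'$. Let $\psi$ solve
$$L\psi=0\ \text{ in }B_{R_0}\setminus\bar B_s,\qquad \psi=0\ \text{ on }\partial B_s,\qquad \psi=1\ \text{ on }\partial B_{R_0}.$$
By comparison, $\psi\ge|x|-s$. Put $\Psi=\max_{\partial B_{4s}}\psi\ge3s$. We first prove
$$\operatorname{osc}_{B_{2s}}u\le Cs^\gamma\Psi.\tag{13}$$

Let $M=\max_{\bar B_s}u$ and
$$k(R)=\max_{\partial B_R}\frac{(u-M)^+}{\psi}.$$
For $2s\le R\le R_0/2$, the function
$$v=k(2R)\psi+4R^2-(u-M)$$
is nonnegative in $B_{2R}\setminus B_s$. Since $\min_{\partial B_R}u\le u(0)+R^2\le M+R^2$, we have $v\ge k(2R)\psi$ at some point of $\partial B_R$. Harnack's inequality for $v$ and $\psi$ along this sphere gives
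$$v\ge c_0k(2R)\psi-CR^2\quad\text{on }\partial B_R,$$
with $c_0\in(0,1)$. As $\psi\ge R/2$ there,
$$k(R)\le(1-c_0)k(2R)+CR.$$
Also $k\le C$ on $[R_0/2,R_0]$. Choose $\gamma\in(0,1)$ with $2^\gamma(1-c_0)<1$. Iteration gives $k(R)\le CR^\gamma$.

It follows that $M_4=\max_{\bar B_{4s}}u$ satisfies $M_4-M\le Cs^\gamma\Psi$. Harnack's inequality for $M_4-u$ in $B_{4s}$ gives
$$\operatorname{osc}_{B_{2s}}u\le C(M_4-M)+Cs^2,$$
which proves (13). The same estimate holds for $u'$, with the same $\psi$.

Replacing $f$ by $-f$ if necessary, assume $c\ge c'$. The function $w=u-u'$ satisfies $Lw=-(c-c')$ outside $B_s$. Hence $w\ge m:=\min_{\bar B_s}w$ on the torus. For $y\in\partial B_{R_0}$, comparison with a multiple of $R_0^2/4-|x-y|^2$ in $B_{R_0/2}(y)$ gives $w(y)\ge m+c_1(c-c')$, with $c_1>0$. Therefore
$$w\ge m+c_1(c-c')\psi\quad\text{in }B_{R_0}\setminus B_s.$$
On $\partial B_{2s}$, Harnack's inequality gives $\psi\ge\Psi/C$. Using (13),
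$$(c-c')\Psi\le C\operatorname{osc}_{B_{2s}}w\le Cs^\gamma\Psi.$$
Cancel $\Psi$ and take the supremum over $f$. ∎

**Comparison with a continuous field.** Suppose $(\hat A,b)\in\mathcal C_\Lambda$, where $\hat A$ is continuous and equals $A$ almost everywhere outside a countable union of balls $B_{s_j}(x_j)$. Fix a smooth $f$ with $|f|\le1$. Mollification and the $W^{2,2n}$ estimate give a constant $\hat c$ and a periodic $\hat u\in W^{2,2n}$ with
$$\hat A:D^2\hat u+b\cdot\nabla\hat u=f-\hat c,\qquad |\hat c|\le1,\qquad |\hat u|\le C.$$
Let $r'$ be any invariant density of any $(A',b')\in\mathcal C_\Lambda$, and put $e=\|A-A'\|_{L^1}+\|b-b'\|_{L^1}$. We claim that
$$\Big|\int fr'-\hat c\Big|\le C\sum_js_j^\gamma+C\|\hat u\|_{W^{2,2n}}\,e^{1/(2n)}.\tag{14}$$

Take $(A_t',b_t',r_t')$ from Lemma 9, and let $\hat A_t$ be mollifications of $\hat A$. Choose smooth $0\le\zeta_j\le1$, equal to $1$ on $B_{s_j}(x_j)$ and supported in $B_{2s_j}(x_j)$. Put
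$$\xi_J=\prod_{j\le J}(1-\zeta_j),\qquad A_{t,J}=\xi_JA_t'+(1-\xi_J)\hat A_t,$$
and let $r_{t,J}$ be the invariant density of $(A_{t,J},b_t')$. Changing one ball at a time, Lemma 10 gives
$$\|r_{t,J}-r_t'\|_{L^1}\le C\sum_js_j^\gamma.$$
Testing the equation for $r_{t,J}$ with $\hat u$, and using (12) and Hölder's inequality,
$$\Big|\int fr_{t,J}-\hat c\Big|\le C\|\hat u\|_{W^{2,2n}}\big(\|A_{t,J}-\hat A\|_{L^{2n}}+\|b_t'-b\|_{L^{2n}}\big).$$
Let $t\to0$ and then $J\to\infty$. The field $A_{t,J}-\hat A$ converges boundedly almost everywhere to $\xi_\infty(A'-A)$. So the limit of the last bracket is at most $Ce^{1/(2n)}$, which proves (14).

**Case 1.** Cover $K$ by open balls with $\sum s_j^\gamma$ arbitrarily small. Extend $A$ continuously from their complement, and project the values onto the convex set $\{I\le A\le\Lambda I\}$. This gives an admissible $\hat A$. Applying (14) with $e=0$ to two invariant densities of $(A,b)$ shows that they coincide.

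**Case 2.** Put $\beta=1-(n-\gamma)/p\in(0,1)$. We use the standard maximal-function truncation. For $M\ge1$, let $\Omega_M$ be the set of $x$ such that
$$\int_{B_s(x)}|\nabla A|^p\le M^ps^\gamma\qquad\text{for all }0<s\le\tfrac1{10}.$$
By the Vitali covering lemma, its complement is covered by balls with
$$\sum_js_j^\gamma\le CM^{-p}\|\nabla A\|_{L^p}^p.$$

For $x\in\Omega_M$, Poincaré's inequality bounds the mean oscillation of $A$ on $B_s(x)$ by $CMs^\beta$. Summing over dyadic radii gives $|A(x)-A(y)|\le CM|x-y|^\beta$ for Lebesgue points $x,y\in\Omega_M$, where $C$ now also depends on $p$. Extend each entry with the same Hölder constant, and project as in Case 1. We obtain $\hat A$ with $[\hat A]_{C^\beta}\le CM$ and $\hat A=A$ almost everywhere on $\Omega_M$.

On balls of radius $M^{-1/\beta}$, the rescaled leading coefficients have uniformly bounded Hölder norm. The interior estimate therefore gives $\|\hat u\|_{W^{2,2n}}\le CM^{2/\beta}$.

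Apply (14) to $r'$, and also to an arbitrary invariant density $r$ of $(A,b)$. Taking the supremum over $f$ gives
$$\|r-r'\|_{L^1}\le CM^{-p}+CM^{2/\beta}e^{1/(2n)}\qquad\text{for all }M\ge1,$$
with $C$ depending also on $\|\nabla A\|_{L^p}$. If $e=0$, letting $M\to\infty$ proves uniqueness. If $0<e\le1$, balancing the two terms proves the stability estimate with
$$\vartheta=\frac{p}{2n\,(p+2/\beta)}.$$
For $e>1$ the estimate is trivial. ∎
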